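\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathscr{A}}
\newcommand{\cF}{\mathscr{F}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Hom}{\operatorname{Hom}}
\renewcommand{\qed}{\hfill$\square$\medskip}

\begin{document}

\title[Higher rank DT invariants \& the monopole cobordism]{On higher rank Donaldson--Thomas invariants \& the monopole cobordism on Calabi--Yau threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Feyzbakhsh and Thomas showed that the generalised Donaldson--Thomas invariants of a Calabi--Yau threefold are determined by those of rank one, provided that the threefold satisfies a conjectural inequality of Bayer, Macr\`\i\ and Toda. We prove this for every projective Calabi--Yau threefold, without that hypothesis. The argument resembles the higher rank monopole cobordism program, where an induction on the rank closes once a moduli space of non-abelian monopoles is known to be empty. We obtain the emptiness by proving the inequality at large volume, in any range where the ranks involved stay bounded.
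\end{abstract}

\maketitle

\section*{Introduction}

On a polarised Calabi--Yau threefold $(X,H)$, Joyce and Song \cite{JS} attach to each Chern character $v$ a rational number $J(v)$ that counts Gieseker semistable sheaves. In rank one these numbers count curves, and they are equivalent to the Gromov--Witten invariants \cite{Pa}. Feyzbakhsh and Thomas \cite{FT0,FT1} proved that the other ranks carry no further information, under the assumption that $X$ satisfies the conjectural inequality of Bayer, Macr\`\i\ and Toda \cite{BMT} for the third Chern character. Weakened forms of this inequality have been established family by family, for instance for quintics \cite{Li} and in \cite{Ko,Liu}. In its original form it fails for some Calabi--Yau threefolds \cite{MS}.

We remove the assumption. Theorem \ref{main} states that {\em on every projective Calabi--Yau threefold, the invariants counting sheaves of dimension at least two, of any rank, are determined by the invariants of rank one}. They are obtained from them by a finite recursion whose coefficients are computed from the cohomology ring, the class $H$ and $c_2(X)$.
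\\

The proof has a four-dimensional analogue. In his study of the Mari\~no--Moore conjecture \cite{MM}, Zentner \cite{Z} couples a connection of rank $N$ to a spinor. The resulting space of monopoles joins the instantons of rank $N$ to reducible loci, each of which is a product of monopoles and instantons of smaller rank. Induction on the rank should then leave only abelian invariants, provided that non-abelian monopoles contribute nothing. On K\"ahler surfaces he shows that their moduli space becomes empty when the equations are perturbed. For sheaves on algebraic surfaces a reduction of this kind is due to Mochizuki \cite{Mo}.

On a threefold the spinor is replaced by a section $\cO(-n)\to E$ with $n\gg0$, as in \cite{JS}. The threefold form of the scheme was found by Feyzbakhsh and Thomas. They regard the pair as an object of class
\[
 v_n=v-\ch\cO(-n)
\]
and vary its tilt stability. One wall plays the part of the instantons and contributes a non-zero multiple of the invariant of $v$. The others play the part of the reducibles. What has to be supplied is the vanishing theorem: the moduli space must become empty before sheaves of rank as large as that of $v$ reappear. This is where the conjectural inequality was needed.

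Our observation is that the estimate behind the vanishing is allowed to depend on the rank. Such an estimate can be proved directly. In Theorem \ref{inequality} we show that for each $\rho$ the Bayer--Macr\`\i--Toda inequality
\[
 \ch_3^\beta(F)\ \le\ \frac{\alpha^2}{6}\,H^2\ch_1^\beta(F)
\]
holds for all $\nu_{\alpha,\beta}$-semistable objects $F$ of slope zero with $H^2\ch_1^\beta(F)\le\rho\,\alpha H^3$, as soon as $\alpha$ is large in terms of $\rho$. A crude bound, obtained on a hyperplane section, improves itself first to an error of order $\Delta^{5/4}$ in the discriminant and then to no error at all.
\\

Several ideas in the proof are borrowed. The class $v_n$, the two inductions (on the rank, and in rank zero on the degree) and the wall-crossing formalism are those of \cite{FT0,FT1}. We redo the analysis of the walls because only a restricted inequality is at our disposal. Decreasing $\alpha$ by induction on the discriminant, and combining Riemann--Roch with the vanishing of morphisms, go back to \cite{Ma,BMS}. The projection argument in Lemma \ref{section} is that of Le Potier and Simpson \cite[Chapter 3]{HL}. Proposition \ref{halphen} is a bound of Halphen type, in the spirit of \cite{MaS}. A version of the program for Fano threefolds is developed in \cite{KM}. Bridgeland stability conditions have recently been constructed in great generality, see \cite{LL}; we do not use them. To our knowledge Theorem \ref{main} has so far been known only under an inequality of the above kind.
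\\

The first section recalls tilt stability and introduces a parameter, the width, in which the computations become short. The second section proves the inequality. The third contains the vanishing theorem and describes the walls of $v_n$. In the fourth we carry out the induction.

\section{Preliminaries, tilt stability and the width}

\subsection{Tilt stability}
Throughout, $X$ is a smooth connected complex projective threefold with $K_X\cong\cO_X$ and $H^1(\cO_X)=0$. Gieseker stability does not change when $H$ is replaced by a multiple, so we take $H$ very ample. We put $N=H^3$. For a class $u\in H^{\rm ev}(X;\Q)$ and a real number $\beta$ write $\ch^\beta=e^{-\beta H}u$ and
\[
 r=\ch_0,\qquad c^\beta=\frac{H^2\ch_1^\beta}{N},\qquad s^\beta=\frac{H\ch_2^\beta}{N},\qquad d^\beta=\frac{\ch_3^\beta}{N}.
\]
The superscript is omitted if $\beta=0$. We call $(r,c,s)$ the {\em triple} of $u$. The slope is $\mu=c/r$, and the discriminant $\Delta=(c^\beta)^2-2rs^\beta$ is independent of $\beta$. We only consider classes for which $r$, $Nc$ and $2Ns$ are integers, as is the case for Chern characters of complexes. Then $N^2\Delta\in\Z$. The Riemann--Roch formula reads $\chi=Nd+c_2(X)\ch_1/12$.

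Let $\cA^\beta\subset D^b(X)$ be the abelian category of two-term complexes $F$ with
\[
 \mu_{\max}(\mathcal H^{-1}(F))\le\beta<\mu_{\min}(\mathcal H^0(F)),
\]
torsion sheaves having slope $+\infty$. For $\alpha>0$ put
\[
 z=s^\beta-\alpha^2r/2,\qquad \nu_{\alpha,\beta}=z/c^\beta .
\]
On $\cA^\beta$ we have $c^\beta\ge0$. If $c^\beta=0$ then $z\ge0$, and one sets $\nu_{\alpha,\beta}=+\infty$. An object $F$ is semistable if $\nu_{\alpha,\beta}(F')\le\nu_{\alpha,\beta}(F/F')$ for all subobjects $0\ne F'\ne F$. We use the following two facts from \cite{BMT} and \cite[Section 3]{BMS}.

\begin{itemize}
\item[(T1)] A semistable object has $\Delta\ge0$ and $H(\ch_1^2-2\ch_0\ch_2)\ge-C_0(c^\beta)^2$, where $C_0$ depends only on $(X,H)$.
\item[(T2)] The objects $\cO(j)$ for $j>\beta$ and $\cO(j)[1]$ for $j<\beta$ are semistable.
\end{itemize}

\subsection{Algebraic preliminaries}
Call a class {\em admissible} if $\Delta\ge0$ and either $r\ne0$ or $c>0$. Let $u$ be admissible, let $w>0$ and put $\alpha=w/2$. There is exactly one $\beta$ with $z(u)=0$ and $c^\beta(u)>0$.

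\begin{definition}
With this $\beta$, the interval of $u$ at width $w$ is $I_w(u)=[a,b]=[\beta-\alpha,\beta+\alpha]$. We put
\[
 M_w=c^\beta=\sqrt{\Delta+r^2\alpha^2},\qquad m^\pm_w=\tfrac12\left(M_w/\alpha\pm r\right),\qquad q_w=6d^\beta-\alpha^2M_w .
\]
An object of class $u$ is $w$-semistable if it lies in $\cA^\beta$ and is $\nu_{\alpha,\beta}$-semistable.
\end{definition}

The inequality of Bayer, Macr\`\i\ and Toda is $q_w\le0$. Tensoring with $\cO(1)$ translates the interval and preserves $M_w$, $m_w^\pm$, $q_w$ and $w$-semistability. We drop the index $w$ when it is clear.

\begin{lemma}\label{numerical}
\begin{enumerate}
\item We have $m^\pm\ge0$ and
\[
 m^+-m^-=r,\qquad m^+m^-w^2=\Delta,\qquad c=m^+b-m^-a .
\]
\item As $w$ grows the intervals increase, $M$ does not decrease, the numbers $m^\pm$ do not increase, and
\[
 \partial_wq=-\frac{\Delta}{m^++m^-}.
\]
\item Let $u=u_1+\dots+u_l$, where $l\ge2$ and the $u_i$ are admissible with $I_w(u_i)=I_w(u)$. Then $M_w$, $m_w^\pm$ and $q_w$ are additive. Moreover $\sum\Delta(u_i)\le\Delta(u)$, and each $\Delta(u_i)$ is smaller than $\Delta(u)$ unless all the triples are proportional. For $y\le w$ we have $\sum M_y(u_i)\le M_y(u)$.
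\end{enumerate}
\end{lemma}
{\em Proof:} Part (1) is immediate. Differentiating $s^\beta=\alpha^2r/2$ gives $\partial_\alpha\beta=-\alpha r/M$, which has absolute value at most $1$. So the intervals increase, and
\[
 \partial_\alpha q=(-6s^\beta+\alpha^2r)\,\partial_\alpha\beta-2\alpha M=-2\alpha\Delta/M .
\]
The rest of (2) follows from the formula for $M$. In (3) additivity is clear, and the claims about $\Delta$ follow from $\Delta=m^+m^-w^2$. The number $M_y$ is the Lorentzian length of the vector $(M_w,\frac r2\sqrt{w^2-y^2})$, so the last claim is the reverse triangle inequality. \qed

\subsection{Walls, boundedness}
A {\em splitting} of $u$ at width $w$ is a decomposition as in Lemma \ref{numerical}(3) in which each $u_i$ is the class of a $w$-semistable object and the triples are not all proportional. We recall the wall and chamber structure \cite[Appendix B]{BMS}, \cite{FT0} and the description of the last chamber \cite[Lemma 2.7]{BMS}, \cite{FT0,FT1}. Neither involves an assumption on $\ch_3$.

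\begin{itemize}
\item[(T3)] Fix a triple and $w_0>0$. Only finitely many triples occur in splittings of classes with this triple at widths $\ge w_0$. Hence only finitely many such widths occur; they are called walls. Semistability is constant between walls and persists in the limit. An object that is semistable at a wall, but not on one side of it, has a filtration whose factors form a splitting.
\item[(T4)] Above the last wall the semistable objects are as follows. For $r>0$ they are the torsion-free sheaves that are semistable for the lexicographic order of $(c/r,s/r)$. For $r=0$ they are the pure two-dimensional sheaves that are semistable for $s/c$. For $r<0$, the sheaf $\mathcal H^{-1}$ is reflexive and slope semistable, and $\dim\mathcal H^0\le1$. For $r=-1$ they are exactly the objects $(L\otimes I^\bullet)^\vee[1]$, where $L$ is a line bundle and $I^\bullet$ is a stable pair in the sense of \cite{PT}.
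\end{itemize}

\begin{lemma}\label{flat}
Let $F$ be $w$-semistable with $\Delta(F)=0$. Then $q_w(F)\le0$. If $r<0$, then $\ch F=re^{\mu H}$.
\end{lemma}
{\em Proof:} There are no walls and $r\neq0$, so (T4) applies. A slope semistable reflexive sheaf with $\Delta=0$ is locally free and has Chern character $re^{\mu H}$; this follows from the Hodge index theorem, Bogomolov's inequality and \cite[Theorem IV.4.1]{Na}. Such a class has $q=0$.

If $r>0$, Bogomolov's inequality shows that $\Delta(F^{\vee\vee})=0$ and that $F^{\vee\vee}/F$ is zero-dimensional. Hence $q(F)\le0$. If $r<0$, then $\Delta(F)=\Delta(\mathcal H^{-1})+2|r|\,s(\mathcal H^0)$. So $\mathcal H^{-1}$ is locally free and $\mathcal H^0$ is zero-dimensional. Then $\operatorname{Ext}^2(\mathcal H^0,\mathcal H^{-1})=0$, so $\mathcal H^0$ is a summand of $F$, and semistability forces it to vanish. \qed

\begin{lemma}\label{bounded}
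Fix a triple, a width $w$ at which $m^-<2$, and a number $d_0$. The $w$-semistable objects with this triple and $d\ge d_0$ form a bounded constructible family. In particular $d$ is bounded above on $w$-semistable objects with this triple.
\end{lemma}
{\em Proof:} We use induction on $\Delta$ and descend through the finitely many walls. The condition $m^-<2$ implies $r\ge-1$, and it passes to larger widths and to the terms of a splitting.

Above the last wall, $\ch_1$ lies in a finite set. For $r\neq0$ this follows from the Hodge index theorem and Bogomolov's inequality, and for $r=0$ the class is effective of fixed degree. For $r\ge0$ the claim is now Langer's boundedness theorem \cite[Theorem 4.4]{La}. For $r=-1$ it is the boundedness of stable pairs of bounded degree whose Euler characteristic is bounded above \cite{PT}.

In a splitting the numbers $d(u_i)$ are bounded above by induction. Their sum is at least $d_0$, so they are bounded below as well. Thus the iterated extensions belonging to the splittings at a given wall form a bounded constructible family. By (T3), we pass from the chamber above the wall to the wall by adding these extensions. We pass on to the chamber below by removing those whose factors are semistable there with decreasing slopes. \qed

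We shall use the following consequence. Given finitely many triples with $r\ge-1$, there is a constant $C$ such that
\begin{equation}\label{finite}
 d(F)\le C\quad\text{if $F$ has one of these triples and is semistable at a width $\ge C$.}
\end{equation}

\section{An a priori bound on the third Chern character}

\subsection{Restriction to a hyperplane section}
Let $G$ be a pure slope semistable sheaf of dimension $p\in\{2,3\}$. For $p=3$ let $\mu=c/r$ and $k=Nr$. For $p=2$ let $\mu=s/c$ and $k=Nc$.

\begin{lemma}\label{section}
For $j\in\Z$ and a general $D\in|H|$ we have
\[
\begin{aligned}
 (h^0+h^2)(G(-j)|_D)&\le2k\,(|\mu-j|+2k+3)^2&&\text{if }p=3,\\
 h^0(G(-j)|_D)&\le k\,(\max(\mu-j,0)+2k)&&\text{if }p=2.
\end{aligned}
\]
\end{lemma}
{\em Proof:} A general linear projection maps the support of $G$ finitely onto $\PP^p$. The direct image $W$ of $G$ is torsion-free of rank $k$. By Riemann--Roch its slope is $\mu-2$ for $p=3$ and $\mu-\frac32$ for $p=2$. The remaining homogeneous coordinates act by maps $W\to W(1)$, and the subsheaves of $G$ correspond to the subsheaves of $W$ that these maps preserve.

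Suppose that two consecutive Harder--Narasimhan slopes of $W$ differed by more than $1$. The step $W'$ between them would satisfy $\Hom(W',(W/W')(1))=0$. It would therefore be preserved and would destabilise $G$. So all these slopes lie within $k$ of $\mu(W)$. We now apply the Grauert--M\"ulich theorem \cite[Chapter 3]{HL} to each factor. On a general line $\ell$ we get $W|_\ell=\bigoplus\cO(a_i)$ with $|a_i-\mu(W)|\le2k$.

For $p=2$ this is the claim. For $p=3$ let $P\supset\ell$ be a general plane and use
\[
 h^0(W|_P(-j))\le\sum_{i\ge j}h^0(W|_\ell(-i)),\qquad h^2(W|_P(-j))\le\sum_{i<j}h^1(W|_\ell(-i)).
\]
Hyperplanes of $\PP^p$ correspond to members of $|H|$, and by semicontinuity the bounds hold for the general member. \qed

\begin{prop}\label{apriori}
There is a constant $K$, depending only on $(X,H)$, with the following property. If $F$ is $w$-semistable, $w\ge2$ and $w^2\ge2NM_w(F)$, then
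\[
 q_w(F)\le K\,w\,M_w(F)\,\big(M_w(F)+w\big).
\]
\end{prop}
{\em Proof:} Write $M=M_w(F)$. In this proof the implied constants depend only on $(X,H)$. Put $A=\mathcal H^{-1}(F)$ and $B=\mathcal H^0(F)$, and let $T\subset B$ be the torsion subsheaf. By semistability, $z\le0$ on subobjects of $F$ and $z\ge0$ on quotients.

{\em Step 1: the cohomology sheaves.} Let $G$ be the first Harder--Narasimhan factor of $A$, or the last one of $B/T$. Then $G[1]$ is a subobject of $F$, respectively $G$ is a quotient. In both cases $z(G)\ge0$. Bogomolov's inequality $2rs^\beta\le(c^\beta)^2$ now gives $|\mu(G)-\beta|\ge\alpha$. The same bound follows for all Harder--Narasimhan factors $G$ of $A$ and of $B/T$. Since $M=c(T)+\sum_G|c^\beta(G)|$, we get
\begin{equation}\label{ranks}
 r(A)+r(B)\le M/\alpha\le w/N .
\end{equation}
Next, $z(A)=z(B)\ge0$, so $s^\beta(A)$ and $s^\beta(B)$ are non-negative. Bogomolov's inequality for the factors of $A$ gives $z(A)\le s^\beta(A)\le M^2/2$. If $T'\subset T$ is a subsheaf, then $z(B/T')\ge0$, and therefore
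\begin{equation}\label{torsion}
 s^\beta(T')\le z(B)\le M^2/2 .
\end{equation}

{\em Step 2: the hyperplane section.} Let $D\in|H|$ be general, so that restriction to $D$ is exact on the finitely many filtrations below. We claim that
\begin{equation}\label{onD}
 h^i(F(-j)|_D)=O\big(M(M+w)\big)\qquad\text{for all $i$ and }|j-\beta|\le w .
\end{equation}
A factor $G$ of $A$ or of $B/T$ has $k\le w\le2|\mu(G)-\beta|$ by (\ref{ranks}). So Lemma \ref{section} gives
\[
 (h^0+h^2)(G(-j)|_D)=O\big(c^\beta(G)^2\big).
\]
Filter $T$ by its largest subsheaf $T_1$ of dimension at most one and by the Harder--Narasimhan filtration of $T/T_1$. Let $T'$ be the step made up of $T_1$ and the factors with $s^\beta>0$. The restriction $T_1|_D$ has length $Ns(T_1)$. By Lemma \ref{section} and (\ref{torsion}),
\[
 h^0(T(-j)|_D)\le Ns^\beta(T')+O\big(M(M+w)\big)=O\big(M(M+w)\big).
\]
Thus for $E=A$ and $E=B$ the numbers $h^0$ and $h^2$ of $E(-j)|_D$ are $O(M(M+w))$. We have $|c^\beta(E)|\le M$ and $w\,r(E)\le2M$, so Riemann--Roch gives
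\[
 \chi(E(-j)|_D)=Ns^\beta(E)+O(wM).
\]
As $s^\beta(E)\ge0$, the number $h^1=h^0+h^2-\chi$ is $O(M(M+w))$ too. This proves (\ref{onD}).

{\em Step 3: back to $X$.} For $j>b$ the object $\cO(j)$ has positive slope, so $H^0(F(-j))=0$ by (T2). For $j<a$ the object $\cO(j)[1]$ has negative slope, so
\[
 H^2(F(-j))=\Hom(F,\cO(j)[1])^*=0 .
\]
Let $j_0=\lfloor\beta\rfloor$. The triangles $F(-j-1)\to F(-j)\to F(-j)|_D$ and (\ref{onD}) yield
\[
 \chi(F(-j_0))\le(h^0+h^2)(F(-j_0))\le\sum_{a-1\le j\le b}(h^0+h^1)(F(-j)|_D)=O\big(wM(M+w)\big).
\]
Finally write $\ch_1(F)=cH+\xi$ with $H^2\xi=0$. By (T1) we have $-H\xi^2\le N\Delta+C_0M^2=O(M^2)$. The Hodge index theorem then gives $c_2(X)\xi=O(M)$. Together with $s^\beta=\alpha^2r/2$ and $\alpha|r|\le M$ this shows
\[
 \chi(F(-j_0))=Nd^\beta(F)+O(wM).
\]
Since $q_w\le6d^\beta$, the proposition follows. \qed

\subsection{Decreasing the width}
Let $F$ be $w$-semistable and $0<w_0\le w$. We let the width $y$ decrease from $w$ to $w_0$, with each object following its own intervals. Whenever an object is about to become unstable, we replace it by the factors provided by (T3). The discriminant is discrete and drops at each replacement, so there are only finitely many replacements.

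Let $\cF_y$ be the resulting collection of $y$-semistable objects. Lemma \ref{numerical} gives
\begin{equation}\label{monotone}
 \sum_{G\in\cF_y}M_y(G)\le M_y(F),\qquad \sum_{G\in\cF_{w_0}}\Delta(G)\le\sum_{G\in\cF_y}\Delta(G),
\end{equation}
and
\begin{equation}\label{gain}
 q_w(F)=\sum_{G\in\cF_{w_0}}q_{w_0}(G)-\int_{w_0}^w\sum_{G\in\cF_y}\frac{\Delta(G)}{(m_y^++m_y^-)(G)}\,dy .
\end{equation}

\begin{lemma}\label{fivefourths}
For each $\rho\ge1$ there is a constant $C_\rho$ such that
\[
 q_w(F)\le C_\rho\,(1+\Delta(F))^{5/4}
\]
for all $w$-semistable $F$ with $m^++m^-\le\rho$ and $w\ge2N\rho$.
\end{lemma}
{\em Proof:} Put $w_0=\min\{w,\,2N\rho(1+\Delta)^{1/4}\}$ and $M_0=M_{w_0}(F)$. As $|r|\le\rho$, we have $M_0\le\sqrt\Delta+\rho w_0/2$.

We check that $2NM_0\le w_0^2$. If $w_0=w$, this follows from $2M_0=(m^++m^-)w$. Otherwise both $2N\sqrt\Delta$ and $N\rho w_0$ are at most $w_0^2/2$.

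By (\ref{monotone}), Proposition \ref{apriori} applies to every member of $\cF_{w_0}$. So (\ref{gain}) gives $q_w(F)\le Kw_0M_0(M_0+w_0)$. Here $w_0=O((1+\Delta)^{1/4})$ and $M_0=O((1+\Delta)^{1/2})$, with constants depending on $\rho$. \qed

\begin{theorem}\label{inequality}
For each $\rho\ge1$ there is a width $w(\rho)$ such that $q_w(F)\le0$ for all $w$-semistable objects $F$ with $m^++m^-\le\rho$ and $w\ge w(\rho)$.
\end{theorem}
{\em Proof:} We decrease the width to $w_0=w/2$. By (\ref{monotone}), every $G\in\cF_y$ has $M_y(G)\le\rho w/2$. Hence $(m_y^++m_y^-)(G)\le2\rho$ and $\Delta(G)\le\rho^2w^2/4$. Now (\ref{monotone}) and (\ref{gain}) give
\[
 q_w(F)\le\sum_{G\in\cF_{w/2}}\Big(q_{w/2}(G)-\frac{w}{4\rho}\,\Delta(G)\Big).
\]
A term with $\Delta(G)=0$ is non-positive by Lemma \ref{flat}. Otherwise $\Delta(G)\ge N^{-2}$, and for large $w$ Lemma \ref{fivefourths} gives
\[
 q_{w/2}(G)\le C_{2\rho}(1+\Delta(G))^{5/4}\le C'\,w^{1/2}\,\Delta(G),
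\]
where $C'$ depends only on $\rho$ and $(X,H)$. So this term is negative once $w^{1/2}>4\rho C'$. \qed

\begin{remark}
Since $m^++m^-=c^\beta/\alpha$, this is the statement made in the introduction. It says nothing about small $\alpha$, where the inequality can fail \cite{MS}.
\end{remark}

\subsection{A sharper bound in rank $-1$}
For admissible classes of rank $0$ or $-1$ we put
\[
 t=w\,m^+,\qquad \tilde q=q+\tfrac14\,t\,w^2 .
\]
Both are additive in splittings whose terms have these ranks. In rank zero, $t=c$ and $\tilde q=6d^{\,s/c}$ do not depend on $w$. In rank $-1$, Lemma \ref{numerical} gives
\begin{equation}\label{minusone}
 \Delta=t(t+w),\qquad a=\mu+t,\qquad \partial_wt=-\frac{t}{2t+w}.
\end{equation}
It follows that
\begin{equation}\label{rate}
 -\partial_w\tilde q=\frac34\cdot\frac{tw^2}{2t+w}\ \ge\ \frac38\,\Delta\qquad\text{whenever }w\ge5t .
\end{equation}

\begin{prop}\label{halphen}
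For each $t_0$ there is a constant $C$ such that $\tilde q_w(F)\le C$ for all $w$-semistable objects $F$ of rank $-1$ with $t\le t_0$ and $w\ge C$.
\end{prop}
{\em Proof:} We decrease the width to $w/2$, but follow only the factor of rank $-1$. Its discriminant is at most $\Delta(F)\le t_0(t_0+w)$. So for large $w$ it has $t\le4t_0$ and $m^+<1$ throughout. No factor of positive rank can then occur, and each splitting has one term of rank $-1$ and further terms of rank zero. We set the latter aside.

By (\ref{minusone}), setting aside a factor $G$ lowers the discriminant by at least $c(G)w/2$. So the factors set aside satisfy $\sum c(G)\le4t_0$. Their number is therefore bounded, and up to twisting they have finitely many triples. By (\ref{finite}) we get $\sum\tilde q(G)\le C$.

Let $F_0$ be the factor of rank $-1$ that remains at width $w/2$. Theorem \ref{inequality} and (\ref{minusone}) give $\tilde q_{w/2}(F_0)\le w\Delta(F_0)/8$. Using (\ref{rate}) we conclude that
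\[
 \tilde q_w(F)\le\sum\tilde q(G)+\tilde q_{w/2}(F_0)-\frac{3}{16}\,w\,\Delta(F_0)\le C .
\]
\qed

\section{The monopole class, vanishing and reducibles}

Fix an admissible class $v$ with $r(v)\ge2$ or $r(v)=0$. For an integer $n\gg0$ put
\[
 \ell_n=\ch(\cO(-n)[1]),\qquad v_n=v+\ell_n .
\]
Let $w_n$ be the width at which the interval of $v$ has left endpoint $-n$. Then $w_n=n+O(1)$ if $r(v)>0$, and $w_n=2n+O(1)$ if $r(v)=0$. In this section the implied constants may depend on $v$ but not on $n$. At width $w_n$ the classes $v$, $\ell_n$ and $v_n$ have the same interval, and
\[
 m^+(\ell_n)=0,\qquad m^-(\ell_n)=1,\qquad q(\ell_n)=0 .
\]

\begin{definition}
An admissible class $u$ is {\em simpler than $v$} at width $w$ if $m_w^-(u)<2$ and
\[
\begin{aligned}
 &m_w^+(u)<r(v)&&\text{in case }r(v)\ge2,\\
 &m_w^+(u)<1\ \text{ and }\ w\,m_w^+(u)<c(v)&&\text{in case }r(v)=0 .
\end{aligned}
\]
\end{definition}

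By Lemma \ref{numerical} and (\ref{minusone}), this property passes to larger widths and to the terms of a splitting. In the first case it implies $-1\le r(u)<r(v)$. In the second it implies that $r(u)=-1$, or that $r(u)=0$ and $c(u)<c(v)$.

\begin{theorem}\label{vanishing}
For every sufficiently large $n$ there is a width $w_-<w_n$, not a wall for $v_n$, with the following properties.
\begin{enumerate}
\item There is no $w_-$-semistable object of class $v_n$.
\item We have $m_w^-(v_n)<2$ for $w\ge w_-$.
\item In a splitting of $v_n$ at a width $w\ge w_-$, either all terms are simpler than $v$, or $w=w_n$ and the splitting is $v+\ell_n$.
\end{enumerate}
\end{theorem}

{\em Proof for $r=r(v)\ge2$:} By Lemma \ref{numerical}, at width $w_n$ we have $m^-(v)=O(n^{-2})$ and $q(v)=O(n)$. So at this width
\[
 m^+(v_n)=r+O(n^{-2}),\qquad m^-(v_n)=1+O(n^{-2}),\qquad q(v_n)=O(n),
\]
and $\Delta(v_n)=rn^2+O(n)$. As $w$ decreases from $w_n$ to $w_n-1$, the number $q_w(v_n)$ therefore grows at a rate of at least a positive constant times $n^2$. So it is positive at some width $w_-=w_n-O(1/n)$ below $w_n$, which we may take not to be a wall. Theorem \ref{inequality} with $\rho=r+2$ proves (1). Since $m^+m^-w^2$ is constant, we have
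\begin{equation}\label{close}
 m_w^+(v_n)\le r+O(n^{-2}),\qquad m_w^-(v_n)\le1+O(n^{-2})\qquad\text{for }w\ge w_- .
\end{equation}
This proves (2).

Now consider a splitting at width $w\ge w_-$ with a term $u_1$ that has $m^+(u_1)\ge r$. Then $m^+(v_n)\ge r$ and $m^-(v_n)\ge1$, so $rw^2\le\Delta(v_n)$. This gives $w=w_n+O(1/n)$. As the intervals are nested, their left endpoint is $a=-n+O(1/n)$.

By (\ref{close}) the other terms have $m^+=O(n^{-2})$. A term of positive rank has $m^+\ge1$, and a term of rank zero has $m^+\ge1/(Nw)$. So the other terms have negative rank. Because $m^-(v_n)<2$, there is exactly one of them, and it has rank $-1$. Call it $u_0$.

By (\ref{minusone}) we have $\Delta(u_0)=O(1)$ and $\mu(u_0)=-n+O(1/n)$. The slope is discrete, so $\mu(u_0)=-n$. Thus $e^{nH}u_0$ has triple $(-1,0,\sigma)$ with $0\le\sigma=O(1)$, and $u_1$ has triple $(r,c(v),s(v)-\sigma)$. These triples lie in a finite set that does not depend on $n$. The identity $v=u_1+(u_0-\ell_n)$ and (\ref{finite}) give
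\[
 d(v)=d(u_1)+d(e^{nH}u_0)-n\sigma\le2C-n\sigma .
\]
As $\sigma$ is discrete, it vanishes for large $n$. Then $u_0=\ell_n$ by Lemma \ref{flat}. Hence $u_1=v$, and $a=-n$, which means $w=w_n$. \qed

{\em Proof for $r(v)=0$:} Write $c=c(v)$. The class $v_n$ has rank $-1$. At width $w_n$ we have $t(v_n)=c$, and $\tilde q(v_n)=\tilde q(v)$ does not depend on $n$. Moreover $\Delta(v_n)=c(c+w_n)\ge cn$. By (\ref{rate}), the number $\tilde q_w(v_n)$ exceeds the constant of Proposition \ref{halphen} for $t_0=c+1$ at some width $w_-=w_n-O(1/n)$ below $w_n$. We may again take $w_-$ not to be a wall. This proves (1). By (\ref{minusone}),
\[
 t(v_n)\le c+O(n^{-2})\qquad\text{for }w\ge w_- .
\]
In particular $m^+(v_n)<1$, which proves (2).

A splitting at width $w\ge w_-$ thus consists of one term $u_0$ of rank $-1$ and at least one term of rank zero. Each of the latter has $t\ge1/N$. So $t(u_0)<c$, and $u_0$ is simpler than $v$.

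Suppose that a term $u_1$ of rank zero has $c(u_1)\ge c$. By discreteness $c(u_1)=c$, and there is no other term of rank zero. Then $t(u_0)=O(n^{-2})$. Also $t(v_n)\ge c$, so $w\le w_n$. It follows from (\ref{minusone}) that $\Delta(u_0)=O(1/n)$, whence $\Delta(u_0)=0$ and $t(u_0)=0$. Now $t(v_n)=c$ forces $w=w_n$, and $\mu(u_0)=a=-n$. By Lemma \ref{flat} we get $u_0=\ell_n$, and so $u_1=v$. \qed

\section{The induction on the rank}

\subsection{The invariants and their wall-crossing}
Let $u$ be admissible. For a width $w$ with $m_w^-(u)<2$ that is not a wall, let $J_w(u)\in\Q$ be the Joyce--Song invariant of the $w$-semistable objects of class $u$. It is zero if there are none. We write $J_{w\pm}(u)$ for its values just above and just below a given width, and $J_\infty(u)$ for its value above the last wall.

We use the formula of Joyce and Song \cite[Theorem 5.18]{JS} in the form given for tilt stability in \cite[Section 4]{FT0}:
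\begin{equation}\label{wcf}
 J_{w-}(u)=J_{w+}(u)+\sum_{u=u_1+\dots+u_l}C(u_1,\dots,u_l)\prod_{i}J_{w+}(u_i).
\end{equation}
The sum is over the splittings at width $w$. The coefficients are universal rational numbers. They depend only on the Euler pairings $\chi(u_i,u_j)$ and on the order of the slopes of the partial sums on the two sides of the wall. For two terms,
\[
 C(u_1,u_2)+C(u_2,u_1)=\pm\chi(u_1,u_2).
\]
The definition of the invariants and the formula rest on two inputs. One is the Behrend function identities for complexes, which hold on every Calabi--Yau threefold \cite{To}. The other is that the semistable objects of a class form a bounded constructible family and that only finitely many decompositions occur. For us this is supplied by (T3) and Lemma \ref{bounded}.

By (T4), for $r(v)\ge0$ the number $J_\infty(v)$ counts the sheaves that are semistable for the reduced Hilbert polynomial without its constant term. As in \cite{FT0}, the same wall-crossing formula compares this with Gieseker stability:
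\begin{equation}\label{gieseker}
 J(v)=J_\infty(v)+\sum C'(v_1,\dots,v_l)\prod_iJ_\infty(v_i).
\end{equation}
Here the finite sum is over decompositions of $v$ whose triples are positive multiples of that of $v$. The coefficients are again universal.

\begin{lemma}\label{start}
The numbers $J_\infty(u)$ with $r(u)=\pm1$ are given by universal expressions in the Gieseker invariants $J$ of rank one. Moreover $J_\infty(\ell_n)=J(\ch\cO)\ne0$.
\end{lemma}
{\em Proof:} In rank one $J_\infty=J$, since both count all torsion-free sheaves. Line bundles on $X$ are rigid. So $J(e^{\lambda})$ is the number of line bundles with rational first Chern class $\lambda$. It equals the order of the torsion subgroup of $H^2(X;\Z)$ if $\lambda$ is integral, and it is zero otherwise.

Dualising and tensoring with a line bundle are isomorphisms of the moduli stack of complexes. By (T4), an invariant $J_\infty$ of rank $-1$ is therefore the product of a number $J(e^\lambda)$ and a stable pair invariant. For $\ell_n$ the second factor is $1$. The generating series of stable pair invariants is the series of invariants of ideal sheaves divided by its part of degree zero \cite{Br}. The invariants of ideal sheaves are the numbers $J(u)/J(\ch\cO)$ with $r(u)=1$ and $\ch_1(u)=0$. \qed

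\subsection{Reduction to rank one}
Let $v$ and $n$ be as in Theorem \ref{vanishing}, with $n$ so large that $w_n$ lies above the last wall of $v$ and $\chi(e^{nH}v)\ne0$. We add up the formulae (\ref{wcf}) for $v_n$ over all walls above $w_-$. The moduli space at $w_-$ is empty, so we obtain
\begin{equation}\label{recursion}
 \pm\chi(e^{nH}v)\,J(\ch\cO)\,J_\infty(v)=J_\infty(v_n)+\sum_{w>w_-}\ \sum C(u_1,\dots,u_l)\prod_iJ_{w+}(u_i).
\end{equation}
The inner sum is over the splittings of $v_n$ at width $w$ all of whose terms are simpler than $v$. This is the threefold counterpart of the cobordism formula envisaged in \cite{Z}, with the instantons on the left and the reducibles on the right. The second sentence of our main result says exactly what is meant by its first.

\begin{theorem}\label{main}
On any polarised Calabi--Yau threefold $(X,H)$, the invariants $J(v)$ of sheaves of dimension at least two are determined by the invariants of rank one, through the finite recursion (\ref{wcf}), (\ref{gieseker}), (\ref{recursion}). Precisely, let $(X',H')$ be a second such threefold, and let
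\[
 \phi:H^{\rm ev}(X;\Q)\to H^{\rm ev}(X';\Q)
\]
be an isomorphism of graded rings that respects integration, takes $H$ to $H'$ and takes $c_2(X)$ to $c_2(X')$. If $J_X(u)=J_{X'}(\phi u)$ for all classes $u$ of rank one, then $J_X(v)=J_{X'}(\phi v)$ for all $v$ with $r(v)>0$, and for all $v$ with $r(v)=0$ and $c(v)>0$.
\end{theorem}
{\em Proof:} We may assume that both polarisations are very ample. Call an invariant {\em determined} if it takes the same value on $u$ and on $\phi u$. The map $\phi$ preserves the numbers $r,c,s,d$ and the Euler pairing. So it preserves intervals, the relation of being simpler, and all coefficients in (\ref{wcf}) and (\ref{gieseker}). In each formula we may sum over the decompositions that occur for either threefold, since the additional terms vanish. Classes with $\Delta<0$ have invariant zero on both sides. By (\ref{gieseker}) it therefore suffices to show that $J_\infty(v)$ is determined for all admissible $v$ with $r(v)\ge0$.

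The ranks $\pm1$ are covered by Lemma \ref{start}. We treat the classes of rank zero next, by induction on $c\in\frac1N\Z$, and then the ranks $2,3,\dots$ in turn. Let $v$ be the class under consideration.

We first claim that $J_{w+}(u)$ is determined whenever $u$ is simpler than $v$ at width $w$. The number $J_\infty(u)$ is determined, because $u$ precedes $v$ in our order. By (\ref{wcf}), the difference $J_{w+}(u)-J_\infty(u)$ is a universal polynomial in numbers $J_{y+}(u_i)$ with $y>w$. Each $u_i$ is simpler than $v$ at width $y$ and has $\Delta(u_i)<\Delta(u)$. The claim follows by induction on the discriminant.

Now choose $n$ and $w_-$ so that Theorem \ref{vanishing} and (\ref{recursion}) hold on both threefolds. This is possible because the proof of that theorem allows us to take the larger of the constants for $X$ and $X'$. The class $v_n$ has rank $r(v)-1$, so $J_\infty(v_n)$ is determined. By the claim, so is the rest of the right hand side of (\ref{recursion}). The factor $\pm\chi(e^{nH}v)J(\ch\cO)$ is determined and non-zero. Hence $J_\infty(v)$ is determined. \qed

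Pardon \cite{Pa} has proved the correspondence between the Gromov--Witten and stable pair invariants of Calabi--Yau threefolds. By \cite{Br}, the stable pair invariants and the invariants of zero-dimensional subschemes give all invariants of ideal sheaves. The zero-dimensional ones depend only on the Euler number of $X$ \cite[Section 6.3]{JS}. So we arrive at the following.

\begin{corollary}
On every polarised Calabi--Yau threefold, the generalised Donaldson--Thomas invariants of sheaves of dimension at least two are determined by the Gromov--Witten invariants, the integral cohomology ring, the Chern classes and the class of the polarisation.
\end{corollary}

\begin{remark}
We have not made explicit how large $n$ has to be in (\ref{recursion}). The identity holds for all sufficiently large $n$, so different choices give relations among the invariants of rank one.
\end{remark}

\end{document}
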